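\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pc}{\mathbf{P}}
\newcommand{\W}{\mathbf{W}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\cc}{\leftrightarrow}
\newcommand{\nc}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\fg}{\mathfrak{g}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Failure of mean-field exponents in three dimensions]{Intersections of Random Currents and the Failure of Mean-Field Exponents for the Three-Dimensional Ising Model}
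\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Above four dimensions, the critical exponents of the Ising model take their mean-field values because random currents tend to avoid each other. We prove that on $\Z^3$, two independent double random currents started at the same point avoid each other with polynomially small probability. We then transfer this to single currents through a converse of the Aizenman--Graham inequality. Our main theorem is that the nearest-neighbour Ising model on $\Z^3$ violates the mean-field laws by a power: for some $c>0$, the susceptibility is at least $c(\beta_c-\beta)^{-1-c}$, the critical magnetisation is at least $ch^{1/3-c}$, and the critical bubble diagram diverges polynomially. In terms of exponents, $\gamma>1$, $\delta>3$ and $\eta<1/2$.
\end{abstract}

\maketitle

\section{Introduction}

Much of what is known about the Ising model outside the plane comes from its graphical representations, and in particular from random currents \cite{Aiz82,GHS}. The sum of two independent currents is tractable, since the switching lemma expresses its connection probabilities through spin correlations. A single current is much less so. Duminil-Copin \cite{DC16} asked how the two compare. Hansen, Kj{\ae}r and Klausen \cite{HKK} showed that the single current has large clusters throughout the ordered phase (see \cite{GPPS,HK} for later work on that phase), and they left the vicinity of the critical point open.

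Near the critical point, the comparison bears directly on the critical exponents. The derivative of the susceptibility is governed by the probability that two single currents started at neighbouring points do not connect. If this probability stays bounded below, then the susceptibility exponent $\gamma$ takes its mean-field value $1$. This is what happens for $d>4$ \cite{Aiz82}, where also the exponent $\delta$ of the critical isotherm equals $3$ \cite{AF}. For $d=4$, the same values hold up to logarithms \cite{AF,AG}.

For $d=3$, mean-field theory is expected to fail: the conformal bootstrap predicts $\gamma\approx1.237$, $\delta\approx4.79$ and $\eta\approx0.036$ \cite{KPSV}. To our knowledge, the best rigorous lower bounds have remained the mean-field ones, $\gamma\geq1$ \cite{GJ} and $\delta\geq3$ \cite{ABF}. The closest result is due to Duminil-Copin and Panis \cite{DCP}. They proved that $\eta\leq1/2$ if it exists, and that the critical bubble diagram in a box of size $L$ is at least $c\sqrt{\log L}$. In the other direction, Pei \cite{Pei} recently obtained a polynomial upper bound on the critical isotherm. All of this is compatible with $\gamma=1$, $\delta=3$ and $\eta=1/2$. In this paper, we exclude each of these three values.

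\subsection{Overview of the results and sketch of proofs}

Consider the nearest-neighbour Ising model on $\Z^3$. Let $\chi(\beta)=\sum_x\langle\sigma_0\sigma_x\rangle_\beta$ be the susceptibility, let $m(\beta,h)$ be the magnetisation in a field $h$, and let $\Lambda_L=[-L,L]^3\cap\Z^3$.

\begin{theorem}\label{thm:main}
There exists $c>0$ such that for all $\beta\in[\beta_c/2,\beta_c)$, $h\in(0,1]$ and $L\geq1$,
\[
\chi(\beta)\geq c(\beta_c-\beta)^{-1-c},\qquad m(\beta_c,h)\geq ch^{1/3-c},\qquad \sum_{x\in\Lambda_L}\langle\sigma_0\sigma_x\rangle_{\beta_c}^2\geq cL^{c}.
\]
\end{theorem}

No assumption is made on the existence of exponents or scaling limits. If $\gamma$, $\delta$ and $\eta$ exist, then the three bounds give $\gamma>1$, $\delta>3$ and $\eta<1/2$ respectively.

The theorem follows from two results on the fourth Ursell function. Write
\[
V(x,y,z,t)=\langle\sigma_x\sigma_y\rangle\langle\sigma_z\sigma_t\rangle+\langle\sigma_x\sigma_z\rangle\langle\sigma_y\sigma_t\rangle+\langle\sigma_x\sigma_t\rangle\langle\sigma_y\sigma_z\rangle-\langle\sigma_x\sigma_y\sigma_z\sigma_t\rangle
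\]
and $\overline V=\sum_{y,z,t}V(0,y,z,t)$. The tree diagram bound \cite{Aiz82} gives $\overline V\leq2\chi^4$. In four dimensions, Aizenman and Duminil-Copin \cite{ADC} improved the tree diagram bound by a power of the bubble diagram, which amounts to a logarithm (see also \cite{Pan}). In three dimensions, we gain a power.

\begin{theorem}\label{thm:tree}
There exist $c,C>0$ such that $\overline V\leq C\chi^{4-c}$ for all $\beta\in[\beta_c/2,\beta_c)$.
\end{theorem}

Aizenman and Graham \cite{AG} bounded $\overline V$ from above in terms of $\chi'=d\chi/d\beta$. We need a bound in the opposite direction.

\begin{theorem}\label{thm:converse}
On $\Z^d$, for every $d\geq2$ and $\beta<\beta_c$, we have $\beta(\chi')^4\leq(2d)^3\chi^4\,\overline V$.
\end{theorem}

Theorem \ref{thm:converse} is proved in Section \ref{sec:single}. It rests on a comparison between single and double currents (Lemma \ref{lem:compare}), which comes from the Cauchy--Schwarz inequality.

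For Theorem \ref{thm:tree}, call a scale \emph{interacting} if, roughly, the block spin at that scale has a sizeable fourth cumulant. We distinguish two cases.

Suppose first that few scales are interacting (Section \ref{sec:free}). We mark vertices at random and remove their clusters. At the other scales, this acts on the two-point function in the way that killing acts on the Green function of a random walk. We deduce that a cluster cannot cross a thin shell without leaving much volume in it. The walk therefore has no long jumps, and the two-point function is almost as large as that of simple random walk. Clusters are then so large that they intersect very often.

Suppose instead that many scales are interacting (Section \ref{sec:interacting}). Each such scale gives two clusters a chance to meet. The difficulty is that these chances are not independent. The mixing property of \cite{ADC} needs scales separated by a power, which leaves too few of them. We replace it by a large deviation estimate. A cluster has a predictable volume across scales, and a moment bound shows that a cluster which avoids the other one cannot have this volume.

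Some of the ingredients have precedents. Lemma \ref{lem:average} adapts the multi-scale second moment argument behind the mixing theorem of \cite{ADC}. Counting first intersections is a standard device for random walks \cite{Law}. The evolution \eqref{eq:riccati} has the same form as that of the covariance matrix in stochastic localisation \cite{Eld}.

\section{Preliminaries: Correlation functions and random currents}\label{sec:prelim}

Throughout, $\beta\in[\beta_c/2,\beta_c)$. Constants $c,C$ are positive, may change from line to line, and never depend on $\beta$. Subscripts indicate further dependencies. We write $|x|$ for the supremum norm.

\subsection{The two-point function}

The letters $S,T$ denote subsets of $\Z^3$ with finite complement. Let $\langle\cdot\rangle_S$ be the free Ising measure on the graph induced by $S$, with $\sigma=0$ outside $S$. Set $G_S(x,y)=\langle\sigma_x\sigma_y\rangle_S$ and define $V_S$ accordingly. We drop the subscript when $S=\Z^3$, and write
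\[
G(x)=G(0,x),\qquad \chi_r=\sum_{x\in\Lambda_r}G(x),\qquad \chi_\infty=\chi,\qquad \zeta_r=\chi_r/r^2.
\]
Kernels act on functions, and a function inside a product acts by multiplication. For example, $G\mu Gh(x)=\sum_{u,y}G(x,u)\mu(u)G(u,y)h(y)$. We write $(f,g)=\sum_xf(x)g(x)$ and $\mu(A)=\sum_{x\in A}\mu(x)$. We extend $V$ multilinearly to functions and set $V(h)=V(h,h,h,h)$.

By Griffiths' inequality, $G_S$ is increasing in $S$. By sharpness \cite{ABF}, $G$ decays exponentially, and $\chi$ is continuously differentiable and diverges as $\beta\uparrow\beta_c$. By the Messager--Miracle-Sol\'e inequalities \cite{MMS}, $G(x)$ is decreasing in each $|x_i|$, and
\begin{equation}\label{eq:mms}
G(x)\geq G(y)\qquad\text{if }|y|\geq3|x|.
\end{equation}
Finally, the sliding-scale infrared bound \cite[Theorem 5.6]{ADC} states that
\begin{equation}\label{eq:sliding}
\chi_r\leq C(r/s)^2\chi_s\qquad\text{for }1\leq s\leq r.
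\end{equation}
In particular, $\chi_{2r}\leq C\chi_r$, which we use without comment.

\begin{lemma}\label{lem:reg}
Let $1\leq s\leq r$, and let $k_r=G(\cdot)\id_{\Lambda_r}$.
\begin{enumerate}
\item[$i)$] $G(x)\leq C\chi_s/s^3$ for $|x|\geq s$, and $G\id_{\Lambda_s}(x)\leq\chi_s\min(1,Cs/|x|)$ for all $x$.
\item[$ii)$] $\sum_xk_r(x)\min(1,s/|x|)\leq C\sqrt{\chi_s\chi_r}$.
\item[$iii)$] $k_r(\Sigma)\leq C\sqrt{\chi_s\chi_r}$ for every slab $\Sigma$ of width $s$ parallel to a coordinate plane.
\item[$iv)$] $\sum_x|k_r(x+u)-k_r(x)|\leq C\sqrt{\chi_s\chi_r}$ for $|u|\leq s$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:mms}, $G(x)\leq C\chi_{|x|}/|x|^3$. Together with \eqref{eq:sliding} and monotonicity in the coordinates, this gives $i)$. In $ii)$ and $iii)$, the dyadic shell of radius $2^js$ contributes at most $C2^{-j}\min(4^j\chi_s,\chi_r)$, and we sum over $j\geq0$. For $iv)$, shift one coordinate at a time. By monotonicity, the sum telescopes outside a slab of width $2s$, so $iii)$ applies.
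\end{proof}

\subsection{The random current model}

A current $\nn$ assigns a non-negative integer to each edge. Its sources are its vertices of odd degree. Let $\Pc_S^A$ be the probability measure on currents in $S$ with sources $A$ and weights $\prod_e\beta^{\nn_e}/\nn_e!$. We write $xy$ for $\{x\}\triangle\{y\}$. It is convenient to use the unnormalised measures
\[
\W_S^{A,B}=\langle\sigma_A\rangle_S\langle\sigma_B\rangle_S\,\Pc_S^A\otimes\Pc_S^B,\qquad \W_S^{A}=\W_S^{A,\emptyset}.
\]
Connections refer to $\nn_1+\nn_2$, and $\Cl_A$ is the set of vertices connected to $A$. We write $\Pc_S$ and $\E_S$ for probability and expectation under $\Pc_S^\emptyset\otimes\Pc_S^\emptyset$. Since $\beta<\beta_c$, all clusters below have finite expected size, and finite-volume identities pass to infinite volume.

The switching lemma \cite{Aiz82,GHS} states that for every function $F$ of $\nn_1+\nn_2$,
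\[
\W_S^{A,B}[F]=\W_S^{A\triangle B}[F\id_{\mathcal F_B}],
\]
where $\mathcal F_B$ is the event that each cluster contains an even number of points of $B$. It yields \cite{Aiz82}
\begin{equation}\label{eq:ursell}
V_S(x,y,z,t)=2\W_S^{zt,xy}[x\cc z],\qquad\text{so that}\qquad 0\leq V_S(x,y,z,t)\leq2G_S(x,y)G_S(z,t).
\end{equation}
Given $\Cl_A=D$, the currents on $S\setminus D$ are independent currents with the remaining sources. Hence, if $F$ depends on the clusters of $x$ and $z$, then
\begin{equation}\label{eq:markov}
\W_S^{xy,zt}[F;\,x\nc A,\ z\nc A]=\E_S\big[\W^{xy,zt}_{S\setminus\Cl_A}[F]\big],
\end{equation}
and likewise without the pair $zt$. For finite $A$, we define the \emph{hitting kernel}
\[
H_{A,S}(x,y)=\W_S^{xy}[x\cc A]=G_S(x,y)-\E_S[G_{S\setminus\Cl_A}(x,y)].
\]
The first two items of the next lemma are known \cite[Proposition A.3]{ADC}.

\begin{lemma}\label{lem:moments}
Let $\mu,f,g\geq0$ and $N=\mu(\Cl_x)$.
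\begin{enumerate}
\item[$i)$] $H_{\{u\},S}(x,y)=G_S(x,u)G_S(u,y)$, so that $\W^{xy}_S[N]=G_S\mu G_S(x,y)$.
\item[$ii)$] $\W^{xy}_S[N^2]\leq2\,G_S\mu G_S\mu G_S(x,y)$.
\item[$iii)$] $(f,H_{A,S}\,\mu G_Sg)^2\leq2\,(f,H_{A,S}\,g)\,(f,G\mu G\mu Gg)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item $i)$ is the switching lemma. By the switching lemma and \eqref{eq:markov},
\[
\W_S^{xy}[u\in\Cl_x,\ x\cc A]=G_S(x,u)G_S(u,y)-\E_S[G_{S\setminus\Cl_A}(x,u)G_{S\setminus\Cl_A}(u,y)].
\]
This is at most $H_{A,S}(x,u)G_S(u,y)+G_S(x,u)H_{A,S}(u,y)$, and taking $A$ to be a point gives $ii)$. It is also at least $H_{A,S}(x,u)G_S(u,y)$. Applying Cauchy--Schwarz to $N\id_{x\cc A}$ then gives $iii)$.
\end{proof}

The next lemma says that when $V$ is small, no single cluster has a large effect.

\begin{lemma}\label{lem:jump}
We have $V_S\leq V$. Moreover, for finitely supported $h\geq0$ and $v\in S$,
\[
\E_S\big[(h,(G_S-G_{S\setminus\Cl_v})h)^2\big]\leq Gh(v)\,V(h,h,h,v).
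\]
\end{lemma}

\begin{proof}
Monotonicity of $V$ in the couplings is due to Camia, Jiang and Newman \cite{CJN}. Here is a direct argument. The derivative of $\langle\sigma_{x_1}\cdots\sigma_{x_4}\rangle$ in the coupling of an edge $uu'$ is the weight of $\{u\nc u'\}$ with sources $x_1,\dots,x_4,u,u'$. On this event, the clusters of $u$ and $u'$ contain $(1,1)$, $(3,1)$ or $(1,3)$ of the $x_i$. Let $\W_{ij}$ be $\W^{ux_i,u'x_j}$ restricted to $\{u\nc u'\}$, let $D=\Cl_u$ and $D'=\Cl_{u'}$, and let $k,l$ be the other two indices. By \eqref{eq:markov} and switching, the three cases have weights $\sum_{i\neq j}\W_{ij}[J(x_k,x_l)]$, where $J$ is respectively
\[
G_{(D\cup D')^c},\qquad\tfrac13(G_{D'^c}-G_{(D\cup D')^c}),\qquad\tfrac13(G_{D^c}-G_{(D\cup D')^c}).
\]
These kernels add up to at most $G$, and $J=G$ gives the derivative of the three products in $V$.

For the second claim, let $\sigma'$ be an independent copy of $\sigma$, and give the clusters independent uniform signs $\xi$. Since $\id_{\mathcal F_B}$ is the average of $\prod_{x\in B}\xi_x$, the switching lemma gives
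\[
\Big\langle(1+\sigma_v\sigma'_v)\prod_{i=1}^4(\sigma_{x_i}-\sigma'_{x_i})\Big\rangle_S=\W_S^{x_1x_2\triangle x_3x_4}\Big[(1+\xi_v)\prod_{i=1}^4(1-\xi_{x_i})\Big].
\]
The integrand vanishes if $v$ is connected to some $x_i$. Otherwise, the factor $1+\xi_v$ averages to $1$. Conditioning on $\Cl_v$, we get $\langle(1+\sigma_v\sigma'_v)X^4\rangle_S=\E_S[\langle X^4\rangle_{S\setminus\Cl_v}]$ for $X=(h,\sigma-\sigma')$. Now,
\[
\langle X^4\rangle_S=12(h,G_Sh)^2-2V_S(h),\qquad\langle\sigma_v\sigma_v'X^4\rangle_S=-24(h,G_Sh)\,G_Sh(v)^2+8G_Sh(v)V_S(h,h,h,v).
\]
By Lemma \ref{lem:moments}$i)$, twelve times the expectation in the statement therefore equals
\[
8G_Sh(v)V_S(h,h,h,v)-2\E_S[V_S(h)-V_{S\setminus\Cl_v}(h)].
\]
We conclude by monotonicity.
\end{proof}

\subsection{Removing clusters}

Let $\kappa\geq0$ have finite support. Sample a sourceless double current on $S_0$, and mark each vertex $v$ at rate $\kappa(v)$ during the time interval $[0,1]$. Let $S_t$ be the set of vertices whose cluster carries no mark at time $t$. This is a Markov process: at rate $\kappa(v)$, the cluster $\Cl_v$ is sampled from $\Pc_{S_t}$ and removed. We refer to it as \emph{killing at rate $\kappa$}. By Lemma \ref{lem:moments}$i)$,
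\begin{equation}\label{eq:riccati}
G_{S_t}+\int_0^tG_{S_u}\kappa G_{S_u}\,du\quad\text{is a martingale.}
\end{equation}
For $S_0=\Z^3$, set $G^\kappa=\E[G_{S_1}]$. By \eqref{eq:markov}, $G^\kappa(x,y)=\W^{xy}[e^{-\kappa(\Cl_x)}]$. Killing at rate $\kappa$ and then at rate $\kappa'$ has the same outcome as killing at rate $\kappa+\kappa'$. Hence, entrywise,
\begin{equation}\label{eq:first}
0\leq G^\kappa-G^{\kappa+\kappa'}\leq G\kappa'G^\kappa.
\end{equation}

\section{Single currents and double currents}\label{sec:single}

The cluster of $z$ in a \emph{single} current with sources $zt$ will be called a \emph{strand}. For a set of vertices $\omega$, let $\rho_S^{zt}(\omega)$ be $G_S(z,t)$ times the $\Pc^{zt}_S$-probability that the strand is $\omega$. We write $\rho^{h}=\sum_{z,t}h(z)h(t)\rho^{zt}$.

Let $a_S(D)$ be the $\Pc_S^\emptyset$-probability that the current vanishes on all edges touching $D\subset S$. This is the ratio of the partition functions on $S\setminus D$ and $S$, and it is decreasing in $S$ by Griffiths' inequality. The weight $\rho^{zt}_S(\omega)$ depends on $S$ only through a factor $a_S(\omega)$, so
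\begin{equation}\label{eq:rho}
\rho^{zt}_S(\omega)\geq\rho^{zt}(\omega)\ \text{ for }\omega\subset S,\qquad\text{and hence}\qquad (G-G_S)(z,t)\leq\rho^{zt}[\omega\not\subset S].
\end{equation}
Given its strand $\omega$, the rest of a current is a sourceless current on $S\setminus\omega$. The following lemma allows us to replace it by a sourceless current on all of $S$.

\begin{lemma}\label{lem:compare}
Let $A,\omega\subset S$ be finite, and let $B$ be an even subset of $A$ or of $\omega$. Set
\[
p=\Pc_S^\emptyset\otimes\Pc_S^B[A\nc\omega],\qquad\tilde p=\Pc_{S\setminus\omega}^\emptyset\otimes\Pc_S^B[A\nc\omega].
\]
Then $p\leq\tilde p\leq\sqrt p$, and so $\frac12(1-p)\leq1-\tilde p\leq1-p$. If $B\subset A$, then also $\tilde p^{\,2}\langle\sigma_B\rangle_S\leq p\,\langle\sigma_B\rangle_{S\setminus\omega}$.
\end{lemma}

\begin{proof}
Sum over the values $D$ of $\Cl_A$ which are disjoint from $\omega$. Let $w(D)$ be the total weight of the pairs of currents in $D$ which have sources $\emptyset$ and $B\cap D$ and which connect all of $D$ to $A$. Set $w'(D)=w(D)\langle\sigma_{B\setminus D}\rangle_{S\setminus D}/\langle\sigma_B\rangle_S$. Then
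\[
p=\sum_Dw'(D)a_S(D)^2,\qquad\tilde p=\sum_Dw'(D)a_S(D)a_{S\setminus\omega}(D).
\]
Thus $p\leq\tilde p$, and by Cauchy--Schwarz, $\tilde p^{\,2}\leq p\sum_Dw'(D)a_{S\setminus\omega}(D)^2$. If $B\subset A$, the last sum equals $\langle\sigma_B\rangle_{S\setminus\omega}/\langle\sigma_B\rangle_S\leq1$. If $B\subset\omega$, then $w'\leq w$, and the sum is at most the total mass of $\Pc_{S\setminus\omega}$.
\end{proof}

Conditioning on the strand in \eqref{eq:ursell} and in Lemma \ref{lem:moments}$i)$, we obtain
\begin{gather}
\sum_\omega\rho^{zt}(\omega)H_\omega(x,y)\leq V(x,y,z,t)\leq2\sum_\omega\rho^{zt}(\omega)H_\omega(x,y),\label{eq:VH}\\
\sum_\omega\rho_S^{zt}(\omega)\,\Pc_S[v\cc\omega]\leq2G_S(z,v)G_S(v,t).\label{eq:volume}
\end{gather}
We also need the following bound, for $h,f\geq0$:
\begin{equation}\label{eq:VD}
V(h,h,h,f)\leq3\sum_\omega\rho^h(\omega)\,(h,(G-G_{\omega^c})f).
\end{equation}
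Indeed, $\sum_\omega\rho^{zt}(\omega)G_{\omega^c}(x,y)$ is the contribution to $\langle\sigma_x\sigma_y\sigma_z\sigma_t\rangle$ of the single currents which separate $\{z,t\}$ from $\{x,y\}$, and the three pairings give disjoint events.

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Nothing used here depends on the dimension. By the switching lemma,
\[
\chi'=\sum_{(a,a')}\sum_y\W^{0a,a'y}[a\nc a']=\sum_{(a,a')}\sum_\omega\rho^{0a}(\omega)\,q(\omega,a'),
\]
where $(a,a')$ runs over ordered pairs of neighbours and $q(\omega,a')=\sum_yG(a',y)\,\Pc^\emptyset_{\omega^c}\otimes\Pc^{a'y}[a'\nc\omega]$. Let $T=\Z^d\setminus\Cl_\omega$. By Lemma \ref{lem:compare} and Cauchy--Schwarz, $q(\omega,a')^2\leq G_{\omega^c}1(a')\,\E[G_T1(a')]$. Write $\Phi(A)=(1,H_A1)$, which is increasing in $A$. By Lemma \ref{lem:moments}$i)$, $\E[G_T1(a')^2]=\Phi(\omega\cup\{a'\})-\Phi(\omega)$. Therefore,
\[
q(\omega,a')^4\leq\chi\,G_{\omega^c}1(a')\,\big(\Phi(\omega\cup\{a'\})-\Phi(\omega)\big).
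\]
Now, $\beta\rho^{0a}(\omega)G_{\omega^c}(a',y)$ is the contribution to $G(0,y)$ of the currents with $\nn_{aa'}=1$ in which deleting this edge separates $0$ from $y$ and leaves $\omega\ni a$ as the cluster of $0$. For a given current, the sets $\omega$ and $\omega\cup\{a'\}$ arising from all such edges form a chain inside the strand. The increments of $\Phi$ thus add up to at most its value on the strand. By \eqref{eq:VH},
\[
\beta\sum_{(a,a')}\sum_\omega\rho^{0a}(\omega)q(\omega,a')^4\leq\chi\sum_y\sum_\omega\rho^{0y}(\omega)\Phi(\omega)\leq\chi\overline V.
\]
The weights $\rho^{0a}(\omega)$ have total mass $2d\chi$, so H\"older's inequality finishes the proof.
\end{proof}

\section{Scales without interaction}\label{sec:free}

From now on, $\beta$ is so close to $\beta_c$ that $\chi$ is large. Let $L_*$ be the largest power of two with $\chi_{L_*}\leq\chi/2$. By \eqref{eq:sliding}, $L_*\geq c\sqrt\chi$.

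\begin{definition}
Let $\fg_r=V(\id_{\Lambda_{2r}})/(r^6\chi_r^2)$. Given $\tau>0$, a power of two $R$ is \textbf{interacting} if $\fg_R\geq\tau$ and $G(x)\geq\tau\chi_R/R^3$ for all $x\in\Lambda_{10R}$. Let $b(r)$ be the number of distinct values of $\lfloor\log_2\chi_R\rfloor$ among interacting $R\leq r$.
\end{definition}

The goal of this section is the following.

\begin{proposition}\label{prop:free}
There exist $\tau,c>0$ and $\sA>1$ such that $\chi_{L_*}\geq cL_*^{15/8}\sA^{-2b(L_*)}$.
\end{proposition}

\subsection{An approximate resolvent identity}

We first show that $G_Sh$ is, up to small errors, at least as large as a suitable local average of itself. For a function $\pi$, write $\pi*g(a)=\sum_u\pi(u)g(a+u)$.

\begin{lemma}\label{lem:average}
For every small $\eps>0$, there exists $\eps_1>0$ such that the following holds. Suppose that $\chi_\ell\leq\eps_1\chi_r$ and $r\leq K\ell$. Then there are $s\leq r$ with $\chi_s\leq\eps^2\chi_r$ and functions $\mu,\pi_1,\pi_2\geq0$ on $\Lambda_s$ such that
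\[
\textstyle\sum\pi_1=1,\qquad|\sum\pi_2-\frac12|\leq C\eps,\qquad\pi_1,\pi_2\leq C_Kr^{-3},\qquad G\mu(x)\leq C\min(1,s/|x|).
\]
Moreover, set $\Pi g=2\pi_1*g-2\pi_2*g$ and $\sd_S(a)=\sum_u\mu(u)(G-G_S)(a,a+u)$. Then, for all $S$ and all bounded $h\geq0$,
\begin{equation}\label{eq:average}
G_Sh\geq\Pi G_Sh-2\|G_Sh\|_\infty\,\sd_S.
\end{equation}
\end{lemma}

\begin{proof}
Let $n=\lceil1/\eps\rceil$ and $s_0=\ell$.For $i\leq n$, let $s_i$ be minimal with $\chi_{s_i}\geq\eps^{-2}\chi_{s_{i-1}}$. For small $\eps_1$, the scale $s=s_n$ satisfies $\chi_s\leq\eps^2\chi_r$. Define
\[
\mu_i=\frac{\id_{\Lambda_{s_i}\setminus\Lambda_\ell}}{\chi_{s_i}-\chi_\ell},\qquad\mu=\frac1n\sum_{i=1}^n\mu_i,\qquad\pi_1(u)=G(u)\mu(u),\qquad\pi_2(u)=G\pi_1(u)\mu(u).
\]
The pointwise bounds follow from Lemma \ref{lem:reg}$i)$. By Lemma \ref{lem:reg}, $G\mu_iG\mu_j(0)$ is at most $1+2\eps^2$ if $i\leq j$, and at most $C\eps$ if $i>j$. Hence $\sum\pi_2\leq\frac12+C\eps$.

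Let $N=\sum_u\mu(u)\id_{a+u\in\Cl_a}$. Expanding $\sum_yh(y)\W_S^{ay}[(1-N)^2]\geq0$ with Lemma \ref{lem:moments} gives \eqref{eq:average} at $a$. If $\sum\pi_2<\frac12$, we add a multiple of $\pi_1$ to $\pi_2$, which preserves \eqref{eq:average}.
\end{proof}

For a random walk, the killed Green function maps $h+\kappa Gh$ to $Gh$. The next lemma is the analogue of this for currents.

\begin{lemma}\label{lem:resolvent}
In the setting of Lemma \ref{lem:average}, let $Q$ be contained in a translate of $\Lambda_r$. Let $0\leq h\leq\id_Q$ and $0\leq\kappa\leq M\id_Q/\chi_r$. Kill at rate $\kappa$, starting from a random set $S_0$ with an arbitrary law. Define
\[
\psi=(\Pi G_{S_0}h)_+,\qquad h_t=h+t\kappa\psi,\qquad g_t=G_{S_t}h_t,
\]
and let $\Delta$ be the maximum of $\E[\sd_{S_0}(v)]$ over $v$ within distance $4r$ of $Q$. Then, for $a\in Q$ and $t\leq1$,
\[
\E[(\psi-g_t)_+(a)]+\E[G\kappa|g_t-\psi|(a)]\leq C_M\big(\eps+\Delta+C_K\sqrt{\fg_r}\big)\chi_r.
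\]
\end{lemma}

\begin{proof}
We have $h_t\leq C_M$ and $0\leq g_t\leq C_M\chi_r$. By \eqref{eq:riccati},
\begin{equation}\label{eq:gt}
g_t=g_0-\int_0^tG_{S_u}\kappa(g_u-\psi)\,du+\mathcal M_t
\end{equation}
for a martingale $\mathcal M$. By \eqref{eq:riccati} and Lemma \ref{lem:reg}$ii)$, we also have $\E[\sd_{S_t}(v)]\leq\Delta+C_M\eps$ for $v$ as above.

Let $Q'$ be the $r$-neighbourhood of $Q$, and let $a\in Q'$. By Lemma \ref{lem:reg}$iv)$, $|k_{3r}*(g_t-\Pi g_t)(a)|\leq C_M\eps\chi_r^2$. The negative part of $g_t-\Pi g_t$ is controlled by \eqref{eq:average}. Hence
\[
\E[k_{3r}*|g_t-\Pi g_t|(a)]\leq C_M(\eps+\Delta)\chi_r^2.
\]
Set $e_t=\max_{v\in Q}\E|\Pi g_t(v)-\Pi g_0(v)|$. Since $|g_t-\psi|\leq|g_t-\Pi g_t|+|\Pi g_t-\Pi g_0|$, we get
\begin{equation}\label{eq:gron}
\E[G\kappa|g_t-\psi|(a)]\leq C_M\big((\eps+\Delta)\chi_r+e_t\big).
\end{equation}

For $v\in Q$, a jump of $\Pi\mathcal M_t(v)$ is at most $C_MC_Kr^{-3}$ times the corresponding jump of $(\id_{Q'},G_{S_t}\id_{Q'})$. By Lemma \ref{lem:jump},
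\[
\E[\Pi\mathcal M_t(v)^2]\leq C_MC_Kr^{-6}V(\id_{Q'})\leq C_MC_K\fg_r\chi_r^2.
\]
Apply $\Pi$ to \eqref{eq:gt}, and use \eqref{eq:gron} and Gr\"onwall's lemma. This bounds $e_t$, and hence \eqref{eq:gron}, as claimed. Finally, \eqref{eq:average} gives $(\psi-g_t)_+\leq|\Pi g_t-\Pi g_0|+C_M\chi_r\sd_{S_t}$.
\end{proof}

\subsection{Thin arms are unlikely}

Fix small constants $c_0$ and $\theta$. Given a power of two $r_0$, let $r_{n+1}$ be the largest power of two with $\chi_{r_{n+1}}\leq\theta\chi_{r_n}$, for as long as there is one. The sequence ends at some $r_N$ with $\chi_{r_N}\leq C/\theta$. We have $\chi_{r_{n+1}}\geq c\theta\chi_{r_n}$ and $r_{n+1}\leq C\sqrt\theta\,r_n$. Define
\[
\kappa_n=\frac{c_0}{\sqrt\theta\,\chi_{r_n}},\qquad\bar\kappa_n=\sum_{j<n}\kappa_j\id_{\Lambda_{r_j}},\qquad p_n=\Big(\frac{r_0}{r_n}\Big)^{1/64}\sA^{b(r_0)-b(r_n)}\sqrt{\frac{\chi_{r_n}}{\chi_{r_0}}}.
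\]

\begin{proposition}\label{prop:arm}
There exist $c_0,\theta,\tau_0,\sA_0,C$ such that for all $\tau\leq\tau_0$, $\sA\geq\sA_0$, $r_0\leq L\leq\infty$ and $n\leq N$,
\[
G^{\bar\kappa_n}\id_{\Lambda_L}(0)\leq Cp_n\chi_L.
\]
\end{proposition}

\begin{proof}
We will choose constants in the order $c_0,\theta,\eps,m,K,\tau_0$.

Let $a$ be uniform in $[0,r_0)^3\cap\Z^3$, and let $Q_n$ be the dyadic cube of side $r_n$ containing $a$. Start from $T_0=\Z^3$. In \emph{stage} $n$, we obtain $T_{n+1}$ from $T_n$ by killing at rate $\kappa_n\id_{Q_n}$. Set
\[
f_n=G_{T_n}\id_{\Lambda_{2L}}/\chi_{2L},\qquad P_n=\E[f_n(a)].
\]
Then $P_{n+1}\leq P_n\leq1$. Since $Q_j\subset a+\Lambda_{r_j}$, translation invariance gives $G^{\bar\kappa_n}\id_{\Lambda_L}(0)\leq\chi_{2L}P_n$.

Call $n$ \emph{good} if $m<n\leq N-m$, $r_{n-m-1}\leq Kr_{n+m}$, and $R=r_{n-m}$ is not interacting. Let $n$ be good. For small $\theta$, we have $\chi_{KR}\geq2\chi_{30R}$, so \eqref{eq:mms} gives $G\geq c_K\chi_R/R^3$ on $\Lambda_{10R}$. For small $\tau_0$, it follows that $\fg_R<\tau$. Hence $\fg_{r_j}\leq C_K\tau$ for $n-m\leq j\leq n$. We take $m$ with $\theta^m\leq\eps_1$, and use the objects of Lemmata \ref{lem:average} and \ref{lem:resolvent} with
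\[
r=r_n,\qquad\ell=r_{n+m},\qquad h=\id_{Q_n},\qquad\kappa=\kappa_nh,\qquad S_0=T_n.
\]

Pair \eqref{eq:gt} with $\id_{\Lambda_{2L}}$. Given $Q_n$, the point $a$ is uniform in $Q_n$ and independent of the stages up to and including $n$. Therefore,
\begin{equation}\label{eq:contract}
\kappa_n\E[\psi(a)f_{n+1}(a)]\leq P_n+\kappa_n\sup_{t\leq1}\E[f_n(a)(\psi-g_t)_+(a)].
\end{equation}
Let $j=n-k$ with $k\geq1$, and let $v$ be within distance $4r$ of $Q_n$. Given $a$ and $T_j$, the expected increase of $\sd(v)$ during stage $j$ is at most $C\kappa_j\sqrt{\chi_s\chi_{r_j}}\leq C_\theta\eps\theta^{k/2}$, by \eqref{eq:riccati} and Lemma \ref{lem:reg}$ii)$. Furthermore, $f_n\leq f_j$. Apply Lemma \ref{lem:resolvent} conditionally on $a$, with the law of $T_n$ biased by $f_n(a)$. It shows that the last term in \eqref{eq:contract} is at most
\[
C_K\sqrt\tau\,P_n+C_\theta\eps\sum_{k=0}^n\theta^{k/2}P_{n-k}.
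\]

Next, we bound $\psi(a)$ from below. We have $Gh(a)\geq c\chi_r$. So Lemma \ref{lem:reg}$iv)$ gives $\Pi Gh(a)\geq3c_1\chi_r$ for an absolute constant $c_1$. Thus $\psi(a)\geq c_1\chi_r$, unless
\[
X(T_n):=\chi_r^{-1}\,\pi_1*(G-G_{T_n})h(a)
\]
exceeds $c_1$. In that case, $X$ has increased by at least $c_12^{-k}$ during some stage $j=n-k$. By \eqref{eq:riccati} and Lemma \ref{lem:reg}, the compensator of this increase is at most
\[
C\kappa_j\sqrt{\chi_r\chi_{r_j}}\leq Cc_0\theta^{(k-1)/2}\leq c_12^{-k-1},
\]
where the last inequality fixes $c_0$. By Markov's inequality, such an increase has conditional probability at most $C_\theta(2\sqrt\theta)^k$ given $a$ and $T_j$. For $k\leq m$, Lemma \ref{lem:jump} bounds the variance of the martingale part by $C_K\tau$, so the probability is also at most $C_K\tau$.

Altogether, for good $n$ and an absolute constant $C_1\geq2$,
\[
P_{n+1}\leq C_1\sqrt\theta\,P_n+\sum_{k=0}^nq_kP_{n-k},\qquad q_k=C_\theta(\eps+\id_{k>m})(2\sqrt\theta)^k+C_K\sqrt\tau\,\id_{k\leq m}.
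\]
Let $\lambda=2C_1\sqrt\theta<1$. Choose $\eps$ small, $m$ large and, once $K$ is fixed, $\tau_0$ small, so that $\sum_kq_k\lambda^{-k}\leq\lambda/2$. By induction, $P_n\leq\lambda^{n-n'}$, where $n'$ is the number of stages before $n$ which are not good. By the definition of good stages,
\[
n'\leq2m+2+(2m+1)\frac{\log(r_0/r_n)}{\log K}+b(r_0)-b(r_n).
\]
For large $K$ and $\sA_0=1/\lambda$, this gives $\lambda^{-n'}\leq C(r_0/r_n)^{1/128}\sA^{b(r_0)-b(r_n)}$. Finally, $\lambda^n\leq C_2^n\sqrt{\chi_{r_n}/\chi_{r_0}}$ for an absolute constant $C_2$, and $C_2^n\leq(r_0/r_n)^{1/128}$ if $\theta$ is small.
\end{proof}

\subsection{Crossing a shell}

We now use that a nearest-neighbour cluster cannot jump over a surface.

\begin{proof}[Proof of Proposition \ref{prop:free}]
Let $\tau\leq\tau_0$ and $\sA\geq\sA_0$ be chosen later. Until then, constants depend on neither. Let $L$ minimise
\[
\Psi(r)=\zeta_r\,r^{1/8}\sA^{2b(r)}
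\]
among powers of two $r\leq L_*$. It suffices to bound $L$ by a constant, since $\Psi(L_*)\geq\Psi(L)\geq L^{-2}$. Suppose, then, that $L$ is large. All scales below are powers of two. By minimality,
\begin{equation}\label{eq:record}
\sA^{b(L)-b(r)}\sqrt{\zeta_L/\zeta_r}\leq(r/L)^{1/16}\qquad\text{for }r\leq L.
\end{equation}

\emph{Step 1: Boundedly many stages block a shell.} Let $4r_0\leq r\leq L$. Define
\[
\Sigma_n=\{x:\ r-2r_n\leq|x|\leq r+2r_n\},\qquad\kappa^{(n)}=\sum_{j<n}\kappa_j\id_{\Sigma_j}.
\]
Let $f$ be a probability measure on $\Lambda_{r/4}$, and let $Y=\Lambda_{L'}\setminus\Lambda_r$ with $2r\leq L'\leq\infty$. For $a\in\Sigma_n$, we have $\kappa^{(n)}\geq\bar\kappa_n(\cdot-a)$, so $G^{\kappa^{(n)}}\id_Y(a)\leq Cp_n\chi_{L'}$ by Proposition \ref{prop:arm}. Also, $Gf(a)\leq C\chi_r/r^3$. By \eqref{eq:first}, passing from $\kappa^{(n)}$ to $\kappa^{(n+1)}$ decreases $(f,G^{\kappa^{(n)}}\id_Y)$ by at most
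\[
C\chi_{L'}\frac{r_n\chi_r}{r\chi_{r_n}}\,p_n\leq C\chi_{L'}\frac Lr\sqrt{\frac{\chi_L}{\chi_{r_0}}}\Big(\frac{r_n}{L}\Big)^{1/32},
\]
where we used \eqref{eq:record}. For $n=N$, we instead remove the clusters of all $a$ with $|a|=r$. Since $\chi_{r_N}\leq C$, Lemma \ref{lem:moments}$i)$ and a union bound give the same estimate for the decrease. Afterwards, $\Lambda_{r/4}$ is disconnected from $Y$, so the correlation vanishes. Summing, we get that for every $n\leq N$,
\begin{equation}\label{eq:shell}
(f,G^{\kappa^{(n)}}\id_Y)\leq C\chi_{L'}\frac Lr\sqrt{\frac{\chi_L}{\chi_{r_0}}}\Big(\frac{r_n}{L}\Big)^{1/32}.
\end{equation}

\emph{Step 2: The scales just below $L$.} Take $r=L$, $L'=\infty$ and $n=0$ in \eqref{eq:shell}. The left-hand side is at least $\chi-\chi_L\geq\chi/2$. Since $r_0$ is arbitrary, we get
\begin{equation}\label{eq:noatom}
\chi_s\leq C(s/L)^{1/16}\chi_L\qquad\text{for }1\leq s\leq L.
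\end{equation}
Thus, we may fix constants $K_1<K_2$ such that $L_1=L/K_1$ satisfies $\chi_{30L_1}\leq\chi_L/2$ and $\chi_{L/K_2}\leq\chi_{L_1}/2$. We set $\sA=\max(\sA_0,2K_2)$. If $L_1$ were interacting, then $b(L)>b(L/K_2)$, and so $\Psi(L)>\Psi(L/K_2)$, which is impossible. On the other hand, \eqref{eq:mms} gives $G\geq c\chi_{L_1}/L_1^3$ on $\Lambda_{10L_1}$. Hence $\fg_{L_1}<\tau$ if $\tau$ is small.

\emph{Step 3: A contradiction.} We take scales $r'\ll r\ll R\ll L_1$ whose ratios are constants, specified below. Let $r_0=r/4$ and let $f$ be uniform on $\Lambda_{r'}$. Set $\kappa=\kappa^{(n)}$, $F=G^\kappa f$ and $\nu=\kappa F$. We write $o(1)$ for a quantity which, for fixed ratios, can be made arbitrarily small by taking first $n$ large, then $\tau$ small and then $L$ large. By \eqref{eq:shell},
\begin{equation}\label{eq:Fupper}
F(\Lambda_{L_1})\leq\chi_r+o(1)\chi_L.
\end{equation}

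By \eqref{eq:noatom}, Lemma \ref{lem:resolvent} applies at scale $L_1$ with $Q=\Lambda_{L_1}$ and $S_0=\Z^3$, for any $\eps$ and with $K$ depending only on $\eps$. Here $\Delta=0$, and $\psi=Gh+O(\eps\chi_L)$ on $Q$ by Lemma \ref{lem:reg}$iv)$. Pairing \eqref{eq:gt} with $f$ gives
\begin{equation}\label{eq:balayage}
(F,h)+(\nu,Gh)=(f,Gh)+o(1)\chi_L\qquad\text{for }0\leq h\leq\id_Q.
\end{equation}
Fix a smooth even function $\varphi$ with $\id_{[-1/2,1/2]^3}\leq\varphi\leq\id_{[-1,1]^3}$, and let $\varphi_s=\varphi(\cdot/s)$. Then $c\chi_s\leq G\varphi_s(0)\leq\chi_s$. By evenness and Taylor's formula, $G\varphi_s(a)=(1+O(r^2/s^2))G\varphi_s(0)$ for $|a|\leq2r\leq s$.

Taking $h=\varphi_{L_1}$ in \eqref{eq:balayage} shows that $\sum\nu\leq2$. Next, take $h=\id_{\Lambda_{r'}}$. Then $(f,Gh)\geq c\chi_{r'}$, while $Gh\leq C\chi_{r'}r'/r$ on the support of $\nu$. Fixing $r/r'$ to be a large absolute constant, we get $F(\Lambda_{r'})\geq c\chi_r$. Finally, for both $s=R$ and $s=L_1$, \eqref{eq:balayage} gives
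\[
\frac{(F,\varphi_s)}{G\varphi_s(0)}=1-\sum\nu+O(r^2/R^2)+o(1).
\]
The left-hand side is at least $c\chi_r/\chi_R$ for $s=R$. By \eqref{eq:Fupper}, it is at most $C\chi_r/\chi_{L_1}+o(1)$ for $s=L_1$. Hence, with absolute constants,
\[
c\leq C\frac{\chi_R}{\chi_{L_1}}+C\frac{\zeta_R}{\zeta_r}+o(1).
\]
By \eqref{eq:noatom}, the first term is small when $L_1/R$ is large. By \eqref{eq:record}, $\zeta_R\leq(L/R)^2\zeta_L\leq(L/R)^2(r/L)^{1/8}\zeta_r$, so the second term is small when $R/r$ is then taken large. This is a contradiction.
\end{proof}

\section{Scales with interaction}\label{sec:interacting}

Now $\tau$ is fixed, and constants may depend on it. Let $R_1<\dots<R_m$ be interacting scales with $\chi_{R_{k+1}}\geq2\chi_{R_k}$. Consider the probability measure
\[
\Q=\frac1\chi\sum_y\W^{0y},
\]
under which we write $\Cl=\Cl_0$. Let $\mathbb H$ be the set of points which are lexicographically smaller than $0$. The goal of this section is the following.

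\begin{proposition}\label{prop:meet}
We have $\Q\otimes\Q[\Cl\cap\Cl'\cap\mathbb H=\emptyset]\leq Ce^{-cm}$.
\end{proposition}

Let $B_k=\Lambda_{5R_k}$, and let $\varrho_k$ be the probability measure on strands which is proportional to $\rho^{\id_{B_k}}$. The normalising constant $(\id_{B_k},G\id_{B_k})$ is of order $R_k^3\chi_{R_k}$. We measure the size of a set $A$ at scale $R_k$ by
\[
\alpha_k(A)=\varrho_k[\omega\cap A\neq\emptyset].
\]

\begin{proposition}\label{prop:hit}
Let $a>0$. If $A$ is finite and $\sum_k\alpha_k(A)\geq am$, then $\Q[\Cl\cap A=\emptyset]\leq C_ae^{-c_am}$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:meet}]
Since $\fg_{R_k}\geq\tau$, \eqref{eq:VD} and \eqref{eq:rho} show that two independent samples of $\varrho_k$ intersect with probability at least $c$. By Lemma \ref{lem:moments}$i)$, $\varrho_k[0\in\omega]\leq C/R_k$. By the symmetry $x\mapsto-x$, the two samples thus intersect in $\mathbb H$ with probability at least $c$, for all but boundedly many $k$.

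Let $\omega_k\sim\varrho_k$ be independent. Retain each of them with probability $1/2$, and let $A$ be the union of the sets $\omega_k\cap\mathbb H$ over the retained $k$. By the above, $\sum_k\alpha_k(A)\geq cm$ except with probability $Ce^{-cm}$. Proposition \ref{prop:hit} then gives
\[
\Q\Big[e^{-\sum_k\alpha_k(\Cl'\cap\mathbb H)}\Big]\leq\Q\Big[\prod_k\big(1-\tfrac12\alpha_k(\Cl'\cap\mathbb H)\big)\Big]=\E\big[\Q[\Cl'\cap A=\emptyset]\big]\leq Ce^{-2am}
\]
for some $a>0$. Thus $\sum_k\alpha_k(\Cl'\cap\mathbb H)\geq am$ except with probability $Ce^{-am}$. We conclude by applying Proposition \ref{prop:hit} again, now to $\Cl'\cap\mathbb H$.
\end{proof}

It remains to prove Proposition \ref{prop:hit}. By passing to a residue class of indices, we may assume that $\chi_{R_{k+1}}/\chi_{R_k}$ exceeds any given constant depending on $a$. Let $A_k=\Lambda_{2R_k}\setminus\Lambda_{R_k}$ and
\[
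\mu_k=\frac{\id_{A_k}}{G\id_{A_k}(0)},\qquad\pi_k(x)=G(x)\mu_k(x),\qquad N_k=\mu_k(\Cl).
\]
Thus $\pi_k$ is a probability measure and $\Q[N_k]=1$. Since $R_k$ is interacting, $G\id_{A_k}(0)\geq c\chi_{R_k}$, and so $G\mu_k\leq C$. By Lemma \ref{lem:reg} and \eqref{eq:sliding}, for $j<k$ and $u,u'\in B_j$,
\begin{equation}\label{eq:sep}
\sum_x|G(u,x)-G(x)|\mu_k(x)+\sum_xG(u,x)|\mu_k(x+u')-\mu_k(x)|+\mu_j(A_j)\max_{x\in A_k}G(u,x)\leq\iota^{k-j}.
\end{equation}
Here, $\iota$ may be taken as small as we like, and we also assume $\chi_{R_k}\leq\iota^2\chi_{R_{k+1}}$. In each lemma below, $\iota$ is assumed small in terms of all other parameters.

\subsection{The volume of an arm}

\begin{lemma}\label{lem:lower}
For every $\eps>0$ and all sufficiently small $s>0$,
\[
\Q\Big[\prod_k(1+sN_k)\leq e^{(1-4\eps)sm}\Big]\leq C_\eps e^{-c_\eps m}.
\]
\end{lemma}

\begin{proof}
We first show that for small $\lambda$ and every set of indices $J$,
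\begin{equation}\label{eq:laplace}
\Q\big[e^{-\lambda\sum_{k\in J}N_k}\big]\leq e^{-\lambda(1-\eps)|J|}.
\end{equation}
After relabelling, $J=\{1,\dots,m\}$. Start from $T_m=\Z^3$, and obtain $T_{k-1}$ from $T_k$ by killing at rate $\lambda\mu_k$. Set $f_k=G_{T_k}1/\chi$ and $F_k=\E[f_k]$, so that $F_0(0)$ is the left-hand side of \eqref{eq:laplace}. Let
\[
U_k=\max_{B_k}F_k,\qquad e_k=\sum_{j>k}\iota^{j-k}U_j.
\]
For $v\in B_k$, translation invariance shows that $F_k(v)$ is obtained from $F_k(0)$ by replacing each $\mu_j$ with $\mu_j(\cdot+v)$. Undo these shifts one at a time, starting with $j=m$. By \eqref{eq:first} and \eqref{eq:sep}, the step for $\mu_j$ changes the value by at most $\iota^{j-k}U_j$. Hence $|F_k(v)-F_k(0)|\leq e_k$.

By Lemma \ref{lem:moments} and the inequality $e^{-x}\leq1-x+x^2/2$,
\[
F_{k-1}(0)\leq F_k(0)-\lambda\E[G_{T_k}\mu_kf_k(0)]+C\lambda^2U_k.
\]
We replace $G_{T_k}$ by $G$ in the middle term. To bound the error, write $G-G_{T_k}=\sum_{j>k}(G_{T_j}-G_{T_{j-1}})$, use $f_k\leq f_j$, and condition on $T_j$. By \eqref{eq:riccati} and \eqref{eq:sep}, the error is at most $\sum_{j>k}G\mu_jG\mu_k(0)\,U_j\leq e_k$. Thus
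\[
F_{k-1}(0)\leq(1-\lambda)F_k(0)+2e_k+C\lambda^2U_k,\qquad U_k\leq F_k(0)+e_k.
\]
For small $\lambda$ and $\iota$, downward induction gives $F_k(0)\leq e^{-\lambda(1-\eps)(m-k)}$ and $U_k\leq2e^{-\lambda(1-\eps)(m-k)}$. This proves \eqref{eq:laplace}.

Now let $M\geq1/\eps$. If $\sum_k\min(N_k,M)\leq(1-3\eps)m$, then $\sum_{k\in J}N_k\leq(1-3\eps)m$ for some $J$ which omits at most $m/M$ indices. By \eqref{eq:laplace}, this has probability at most $e^{-\lambda\eps m}$ for each such $J$. For large $M$, there are at most $e^{\lambda\eps m/2}$ such sets. On the complementary event, the product exceeds $e^{(1-4\eps)sm}$, provided that $sM\leq\eps$.
\end{proof}

\subsection{The volume of an obstructed arm}

Let $1/s$ be a large integer. For $k<m-1/s$, let $\nu_k=s\sum_{l=k+2}^{k+1+1/s}\mu_l$, and set $\nu_k=0$ otherwise. The quantity
\[
D_k(S)=(\pi_k,(G-G_S)\nu_k)\in[0,2]
\]
measures how much the complement of $S$ obstructs correlations between $A_k$ and the larger scales.

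\begin{lemma}\label{lem:upper}
For all small $\eps$ and $s$, and for every $S$,
\[
\frac1\chi\sum_y\W_S^{0y}\Big[\prod_k(1+sN_k)\Big]\leq\exp\Big((1+4\eps)sm-\frac s{20}\sum_kD_k(S)\Big).
\]
\end{lemma}

\begin{proof}
Expanding the product leads to terms $\W_S^{0y}[B\subset\Cl]$, where $B$ has at most one point in each $A_k$. By the switching lemma, such a term is at most $\langle\sigma_0\sigma_y\sigma_B\rangle_S\langle\sigma_B\rangle_S$ if $|B|$ is even, and at most $\langle\sigma_0\sigma_B\rangle_S\langle\sigma_y\sigma_B\rangle_S$ if $|B|$ is odd. By Newman's Gaussian inequality \cite{New1}, each factor is at most the sum over pairings of products of $G_S$. The union of the two pairings consists of a path from $0$ to $y$ and some cycles. Each path arises in one way, and each cycle in at most as many ways as it has orientations. We sum over paths and cycles separately, giving a point $v\in A_k$ the weight $s\mu_k(v)$.

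By \eqref{eq:sep}, a step of a cycle from $A_j$ to $A_k$ contributes a factor at most $2s$ if $k>j$, and at most $s\iota^{j-k}$ if $k<j$. Here, we root the cycle at its lowest index and use the third term of \eqref{eq:sep} for the closing step. A cycle goes as far down as it goes up, so we may bound every factor by $2s\iota^{|j-k|/2}$ instead. For small $\iota$, the cycles rooted in a given $A_j$ have total weight at most $\eps s$. Hence, all cycles together contribute a factor at most $e^{\eps sm}$.

For the paths, the last step contributes $G_S1/\chi\leq1$. Define
\[
w_k=(1+\eps)\big(1+\eps-\tfrac1{20}D_k(S)\big)\leq2,\qquad\phi_j=\prod_{k>j}(1+sw_k),
\]
so that $\phi_j=1+s\sum_{k>j}w_k\phi_k$. For $v\in A_j$, let
\[
\vartheta(v)=1-\tfrac1{20}(G-G_S)\nu_j(v)\in[\tfrac12,1],\qquad\Phi(v)=(1+\eps)\phi_j\vartheta(v).
\]
If $v\in A_j$ and $k>j$, then \eqref{eq:sep} gives $G\mu_k\Phi(v)\leq w_k\phi_k$. If also $k\leq j+1+1/s$, then $\Phi\geq\phi_j/20$ on $A_k$. Hence
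\[
1+s\sum_{k>j}G_S\mu_k\Phi(v)\leq\phi_j-\tfrac1{20}\phi_j(G-G_S)\nu_j(v)=\phi_j\vartheta(v).
\]
Moreover, $s\sum_{k<j}G\mu_k\Phi(v)\leq2\phi_j\sum_{i\geq1}(2\iota)^i\leq\eps\phi_j/2$. Therefore,
\[
1+s\sum_{k\neq j}G_S\mu_k\Phi\leq\Phi\qquad\text{on }A_j.
\]
Iterating, the paths starting at $v$ have total weight at most $\Phi(v)$. The paths starting at $0$ have total weight at most $1+s\sum_kw_k\phi_k=\phi_0$, which gives the claim.
\end{proof}

\subsection{Obstacles attached to a set}

We now show that the sourceless clusters which meet $A$ obstruct many scales. This is where the assumption $\fg_{R_k}\geq\tau$ enters. The constants in this subsection do not depend on $s$ or $\iota$. In the first two lemmata, we fix $2\leq k\leq m-1/s$ and abbreviate $R=R_k$, $B=B_k$, $\pi=\pi_{k-1}$ and $\nu=\nu_{k-1}$. By \eqref{eq:sep}, $\frac12\leq G\nu\leq2$ on $B$.

\begin{lemma}\label{lem:block}
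There exist $c_1,c_2,c>0$ with the following property. Call a set $\omega$ \emph{$k$-blocking} if $D_{k-1}(\omega^c)\geq c_1$, and call a pair $z,t\in B$ \emph{long} if $|z-t|\geq c_2R$. Then
\[
\sum_{(z,t)\text{ long}}\rho^{zt}[\omega\text{ is $k$-blocking}]\geq cR^3\chi_R.
\]
\end{lemma}

\begin{proof}
Let $h=\id_{\Lambda_{2R}}$. By \eqref{eq:VH}, the average of $(h,H_\omega h)$ with respect to $\rho^h$ is at least $cR^3\chi_R$. Lemma \ref{lem:moments}$iii)$ with $f=\mu=h$ and $g=\nu$ gives $(h,H_\omega\nu)\geq c(h,H_\omega h)^2/(R^3\chi_R^2)$. By Jensen's inequality and \eqref{eq:VH}, we get $V(h,h,h,\nu)\geq cR^6\chi_R$. By \eqref{eq:VD}, some $x\in\Lambda_{2R}$ therefore satisfies
\[
\sum_\omega\rho^h(\omega)\,(G-G_{\omega^c})\nu(x)\geq cR^3\chi_R.
\]
Translate $x$ to an arbitrary point of $A_{k-1}$. The translate of $h$ is at most $\id_B$, and by \eqref{eq:sep}, the translate of $\nu$ may be replaced by $\nu$ at a cost of $C\iota R^3\chi_R$. Averaging over $\pi$ gives $\varrho_k[D_{k-1}(\omega^c)]\geq c$. Since $D_{k-1}\leq2$, this proves the claim without the restriction to long pairs.

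Since $G-G_{\omega^c}\leq H_\omega$, \eqref{eq:VH} and \eqref{eq:ursell} give
\[
\rho^{zt}[\omega\text{ is $k$-blocking}]\leq V(\pi,\nu,z,t)/c_1\leq2\,G\pi(z)G\nu(t)/c_1.
\]
So the pairs which are not long contribute at most $Cc_2^3R^3\chi_R$, and we take $c_2$ small.
\end{proof}

The next lemma must be applied after other clusters have been removed. We measure their effect by $\Delta_k(S)=\varrho_k[\omega\not\subset S]$.

\begin{lemma}\label{lem:rate}
There exists $\eps_0=\eps_0(a)>0$ such that if $\alpha_k(A)\geq a/2$ and $\Delta_k(S)\leq\eps_0$, then
\[
\sum_{z\in B\cap S}\Pc_S[\Cl_z\text{ is $k$-blocking and meets }A]\geq c_a\chi_R.
\]
\end{lemma}

\begin{proof}
Here, constants may depend on $a$ but not on $\eps_0\leq a/4$. Let $H=H_{A\cap S,S}$ and $D=G-G_S$. By \eqref{eq:rho},
\[
(\id_B,H\id_B)\geq cR^3\chi_R,\qquad(\id_B,D\id_B)\leq C\eps_0R^3\chi_R.
\]
We say that a statement holds for \emph{most} points, or pairs of points, in $B$ if it fails for a proportion at most $C\sqrt{\eps_0}$. By Markov's inequality, $D\id_B(t)\leq\sqrt{\eps_0}\chi_R$ for most $t$, and $G\id_BD(t,z)\leq\sqrt{\eps_0}\chi_R^2/R^3$ for most pairs.

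Recall that $G\geq\tau\chi_R/R^3$ on $B\times B$. For small $\eps_0$, most $t$ thus satisfy $\sum_{u\in B}H\id_B(u)G_S(u,t)\geq c\chi_R^2$. Lemma \ref{lem:moments}$iii)$ with $f=\mu=\id_B$ and $g=\id_{\{t\}}$ then gives $H\id_B(t)\geq c\chi_R$. In turn, most pairs satisfy $H\id_BG_S(t,z)\geq c\chi_R^2/R^3$. For a long pair, $G\id_BG\id_BG(t,z)\leq C\chi_R^3/R^3$, since one of the three steps has length at least $c_2R/3$. A second use of Lemma \ref{lem:moments}$iii)$ shows that most long pairs satisfy
\[
H(z,t)\geq c\chi_R/R^3.
\]

Let $E_z$ be the event in the statement. By the switching lemma, $\Pc_S[E_z,\,z\cc t]=\W_S^{zt,zt}[E_z]$. Condition on the strand $\omega$ of the first current, and apply Lemma \ref{lem:compare} with sources $zt\subset\omega$. Together with \eqref{eq:rho}, this gives
\[
\Pc_S[E_z,\,z\cc t]\geq\tfrac12\,\rho^{zt}[\omega\subset S,\ \omega\text{ is $k$-blocking}]\,H(z,t).
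\]
Let $Z_z$ be the number of $t\in\Cl_z$ which form a long pair with $z$. For long pairs, $G(z,t)\leq C\chi_R/R^3$. So for small $\eps_0$, Lemma \ref{lem:block} yields $\sum_z\E_S[Z_z\id_{E_z}]\geq c\chi_R^2$. By Lemma \ref{lem:moments}$ii)$ with $x=y=z$, we have $\sum_z\E_S[Z_z^2]\leq C\chi_R^3$. Cauchy--Schwarz finishes the proof.
\end{proof}

\begin{lemma}\label{lem:many}
There exists $c_3=c_3(a)>0$ such that if $\sum_k\alpha_k(A)\geq am$ and $m$ is large in terms of $a$ and $s$, then
\[
\Pc\Big[\sum_kD_k(\Z^3\setminus\Cl_A)\leq c_3m\Big]\leq2e^{-c_am}.
\]
\end{lemma}

\begin{proof}
We explore the double current in stages $j=m,m-1,\dots,1$. In stage $j$, we kill at rate $\lambda\id_{B_j}/\chi_{R_j}$, where $\lambda$ is a small constant. Let $k\leq j$. By \eqref{eq:rho}, \eqref{eq:volume} and Lemma \ref{lem:reg}, the conditional expected increase of $\Delta_k$ during stage $j$ is at most
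\[
\frac{2\lambda}{\chi_{R_j}}\cdot\frac{\sum_{v\in B_j}G\id_{B_k}(v)^2}{(\id_{B_k},G\id_{B_k})}\leq C\lambda\sqrt{\chi_{R_k}/\chi_{R_j}}\leq C\lambda\iota^{j-k}.
\]
Say that stage $j$ \emph{spoils} $k<j$ if this increase exceeds $\eps_02^{k-j-1}$. Let $X_j$ be the number of indices spoiled by stage $j$. By Markov's inequality, the conditional expectation of $e^{X_j}$ is at most $1+C\iota/\eps_0$. Hence, except with probability $e^{-am/16}$, at most $am/8$ indices are spoiled.

At least $am/2$ indices satisfy $\alpha_k(A)\geq a/2$. On the above event, at least $am/4$ of them are unspoiled and lie in $[2,m-1/s]$. Whether $k$ is such an index is known at the start of stage $k$, and at that time $\Delta_k\leq\eps_0/2$. For small $\lambda$, with conditional probability at least $1/2$, we have $\Delta_k\leq\eps_0$ throughout the stage. By Lemma \ref{lem:rate}, as long as this holds, $k$-blocking clusters meeting $A$ are removed at rate at least $c_a\lambda$. So the stage removes such a cluster with conditional probability at least $c_a$.

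Such a cluster is contained in $\Cl_A$, so $D_{k-1}(\Z^3\setminus\Cl_A)\geq c_1$ by Griffiths' inequality. A Chernoff bound for the number of successful stages finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hit}]
Take $\eps\leq c_3/200$ small, then $s$ small, and then $\iota$ small. We may assume that $m$ is large. Let $S=\Z^3\setminus\Cl_A$. By \eqref{eq:markov}, the restriction of $\Q$ to $\{\Cl\cap A=\emptyset\}$ is the $\Pc$-average of the measures $\chi^{-1}\sum_y\W_S^{0y}$, each of which has mass at most $1$. We discard the exceptional events of Lemmata \ref{lem:lower} and \ref{lem:many}. By Markov's inequality and Lemma \ref{lem:upper}, the remaining mass is at most
\[
\exp\big(8\eps sm-c_3sm/20\big)\leq e^{-2\eps sm}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Let $\Cl$ and $\Cl'$ denote the clusters of the sources in two independent double currents, and set
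\[
\I=\sum_{y,z,t}\W^{0y}\otimes\W^{zt}[\Cl\cap\Cl'\neq\emptyset].
\]
By \eqref{eq:VH}, $\overline V\leq2\I$. Theorem \ref{thm:tree} is therefore a consequence of the following.

\begin{proposition}\label{prop:I}
We have $\I\leq C\chi^{4-c}$.
\end{proposition}

\begin{proof}
Since $\I\leq\chi^4$ by Lemma \ref{lem:moments}$i)$, we may assume that $\chi$ is large. Write $L=L_*$. By the switching lemma and \eqref{eq:markov}, every finite set $A$ satisfies
\begin{equation}\label{eq:twoarms}
\sum_{x,y}\W^{xy}[0\in\Cl_x,\ \Cl_x\cap A=\emptyset]=\E\big[G_{\Z^3\setminus\Cl_A}1(0)^2\big]\leq\chi^2\,\Q[\Cl\cap A=\emptyset].
\end{equation}

\emph{Case 1: $\sA^{b(L)}>L^{1/64}$.} Sum over the lexicographically smallest point of $\Cl\cap\Cl'$, and translate it to the origin. Applying \eqref{eq:twoarms} to each of the two clusters gives
\[
\I\leq\chi^4\,\Q\otimes\Q[\Cl\cap\Cl'\cap\mathbb H=\emptyset].
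\]
Proposition \ref{prop:meet} applies with $m\geq b(L)/2\geq c\log L$. Hence $\I\leq C\chi^4L^{-c}$.

\emph{Case 2: $\sA^{b(L)}\leq L^{1/64}$.} By Proposition \ref{prop:free}, $\chi_L\geq cL^{7/4}$. We use Proposition \ref{prop:arm} with $r_0=L$, and with $n$ such that $v=\chi_{r_n}$ is of order $L^{-1/8}\chi_L$. Then $p_n\leq CL^{-1/32}$ and $\bar\kappa_n\leq C\id_{\Lambda_L}/v$. Taking $A$ in \eqref{eq:twoarms} to be a Poisson set with intensity $\bar\kappa_n$, we get
\[
\sum_{x,y}\W^{xy}[0\in\Cl_x,\ |\Cl_x\cap\Lambda_L|\leq v]\leq C\chi\,G^{\bar\kappa_n}1(0)\leq C\chi^2L^{-1/32}.
\]
Suppose that $u\in\Cl\cap\Cl'$. Either one of the two clusters has at most $v$ points in $u+\Lambda_L$, or both have at least $v$ points in $w+\Lambda_{2L}$ for some $w\in L\Z^3$. We bound the first possibility by summing over $u$. We bound the second by summing over $w$ and using Markov's inequality with Lemma \ref{lem:moments}$i)$. This gives
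\[
\I\leq C\chi^4\big(L^{-1/32}+L^3/v^2\big)\leq C\chi^4L^{-1/32}.
\]
In both cases, we conclude from $L\geq c\sqrt\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorems \ref{thm:tree} and \ref{thm:converse}, $\chi'\leq C\chi^{2-c}$ for some $c\in(0,1)$. So $\chi^{-(1-c)}$ is Lipschitz, and it vanishes at $\beta_c$. Hence $\chi(\beta)^{1-c}\geq c'/(\beta_c-\beta)$, which is the first bound.

For the second bound, let $\mathcal S$ be the sum of the spins in a box with free boundary conditions. By the Lee--Yang theorem, $\langle e^{h\mathcal S}\rangle=\prod_j(1+h^2/t_j^2)$ with real $t_j$ \cite{New2}. The expectation of $\mathcal S$ in the field $h$ is thus
\[
\sum_j\frac{2h}{t_j^2+h^2}\geq2h\sum_jt_j^{-2}-2h^3\sum_jt_j^{-4}=h\langle\mathcal S^2\rangle-\frac{h^3}6\big(3\langle\mathcal S^2\rangle^2-\langle\mathcal S^4\rangle\big).
\]
Letting the box grow and using Griffiths' inequality and Theorem \ref{thm:tree}, we get
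\[
m(\beta_c,h)\geq m(\beta,h)\geq\chi h-C\chi^{4-c}h^3.
\]
For small $h$, choose $\beta$ with $C\chi^{3-c}h^2=1/2$. Then $m(\beta_c,h)\geq c'h^{1-2/(3-c)}$, and this exponent is less than $1/3$. The remaining $h$ follow by monotonicity.

For the third bound, Lemma \ref{lem:moments} shows that under the measure defining $\I$, the variable $|\Cl\cap\Cl'|$ has integral $\chi^4$. Its square has integral at most $4\chi^4\sum_xG(x)^2$. By Cauchy--Schwarz and Proposition \ref{prop:I},
\[
\sum_xG(x)^2\geq\frac{\chi^4}{4\I}\geq c\chi^c.
\]
For large $L$, choose $\beta$ with $\chi=L$. Since $G(x)\leq C/|x|$, the points outside $\Lambda_L$ contribute at most $C$. As $G$ is increasing in $\beta$, the third bound follows.
\end{proof}

\section{Perspective}

\subsection{The size of the exponents}

The constant in Theorem \ref{thm:main} is very small, and we have not computed it. Nearly all of the loss occurs in Theorem \ref{thm:tree}. For comparison, the conjectural scaling $\overline V\asymp\chi^2\xi^3$ and $\chi\asymp\xi^{2-\eta}$, where $\xi$ is the correlation length, would turn Theorem \ref{thm:converse} into $\gamma\geq4(2-\eta)/(7-2\eta)\approx1.13$.

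Our arguments take place at $\beta<\beta_c$, and they leave the spontaneous magnetisation open.

\begin{question}
Is there $c>0$ such that $m(\beta,0^+)\geq c(\beta-\beta_c)^{1/2-c}$ on $\Z^3$ as $\beta\downarrow\beta_c$?
\end{question}

\subsection{The single current and the loop $\mathrm{O}(1)$ model at criticality}

In the double current, $\Pc[0\cc x]=\langle\sigma_0\sigma_x\rangle^2$. The third bound of Theorem \ref{thm:main} thus has the following geometric form.

\begin{corollary}
For the critical sourceless double random current on $\Z^3$, we have $\E[|\Cl_0\cap\Lambda_L|]\geq cL^c$.
\end{corollary}

In \cite[Section 6.2]{HKK}, it is conjectured that the clusters of the critical loop $\mathrm O(1)$ model have finite expected size for $d\geq3$. We do not settle this. Lemma \ref{lem:compare} compares single and double currents which carry sources, and we know of no such comparison for sourceless cluster sizes.

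\begin{question}
Does the critical sourceless single current on $\Z^3$ have infinite expected cluster size? Does the critical loop $\mathrm O(1)$ model?
\end{question}

\end{document}
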